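\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Pb}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\dist}{dist}

\title[The sharp range of nonexistence of Levi flat submanifolds]
{A Chow theorem for Levi flat submanifolds and the sharp range of their nonexistence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{\bf Introduction}

This paper determines the dimensions in which a compact Levi flat manifold can lie in complex projective space. For $p\ge2$ we show that $\Pb^v$ contains a compact smooth Levi flat submanifold of real dimension $2p+1$ exactly when $v\ge 2p+1$. We also find the exact range in quadrics, Lagrangian Grassmannians and spinor varieties, and the range up to one value in Grassmannians. The proof has two parts. The first is a theorem of Chow type: a Levi flat submanifold without transverse invariant measure is a real hypersurface in an algebraic variety $X$ of dimension $p+1$. The second concerns the cohomology class in $X$ of a harmonic current of the Levi foliation. In the critical case $v=2p$, intersecting the submanifold with its small translates shows that this class satisfies the Hodge index inequality in reverse. On the other hand the densities of the harmonic current produce a closed current, which forces the usual inequality to be strict.

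Ni and Wolfson [N-W] used Morse theory to exclude real analytic Levi flat submanifolds of $\Pb^v$ when $v<2p$, and proved a similar result in every irreducible compact Hermitian symmetric space. They asked whether analyticity is needed. Levi flat hypersurfaces of $\Pb^v$, $v\ge3$, were excluded by Lins Neto [LN] in the real analytic case, by Siu [S] in the smooth case and by Cao and Shaw [C-S] in the Lipschitz case. Brinkschulte [B1] treated generic Levi flat submanifolds of higher codimension (see also [F-S-W]); that class meets ours only in the hypersurfaces. As far as we know, the case $v=2p$ and the bounds for the ordinary and Lagrangian Grassmannians are new even for real analytic submanifolds. The case $p=1$, $v=2$ is listed as open in the survey [Sh], and our method says nothing about it.

Several ideas come from earlier work. The dynamical input is the theorem of Deroin and Kleptsyn [D-K]. The passage from a positive normal bundle to pseudoconcavity, and from there to algebraicity, follows Brunella [Br], Siegel and Andreotti [A]; compare [B2]. The energy of a harmonic current and the vanishing of its geometric self-intersection were introduced for laminations in surfaces by Forn\ae ss and Sibony [F-S]. The sign computation in Section 4 is a case of the Hodge index theorem for $\p\db$-exact forms, as in [K]. The last step is a substitute for Barth's theorem [Ba] that a smooth $(p+1)$-fold in $\Pb^{2p}$ has $b_2=1$.

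\section{\bf Definitions and statements of the results}

Smooth means $C^\infty$. Submanifolds are embedded, connected and without boundary. Let $V$ be a complex manifold of dimension $v$. A smooth submanifold $M\subset V$ of real dimension $2p+1$, $p\ge1$, is {\it Levi flat} if it has a smooth codimension one foliation $\F$ whose leaves are immersed complex submanifolds. We write
$$c=v-p$$
for the complex codimension of the leaves. A {\it transverse invariant measure} is a nonzero locally finite measure on the transversals of $\F$ that is invariant under holonomy. A compact leaf gives one.

Our main result is the following.

\begin{thm}\label{main}
Let $p\ge2$. There is a compact smooth Levi flat submanifold of dimension $2p+1$ in $\Pb^v$ if and only if $v\ge2p+1$.
\end{thm}

Now let $V=G/P$ be a rational homogeneous manifold, for instance a Hermitian symmetric space of compact type. The obstruction is then expressed by Schubert calculus.

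\begin{thm}\label{schubert}
Suppose that a rational homogeneous manifold $V$ contains a compact smooth Levi flat submanifold of dimension $2p+1$, $p\ge2$. Then $V$ has Schubert classes $s$ and $s'$, of complex codimensions $c$ and $c+1$, such that
$$s\cdot s'=0,\qquad s'\cdot s'=0.$$
\end{thm}

\begin{thm}\label{classical}
Let $2\le p<v$. A compact smooth Levi flat submanifold of dimension $2p+1$ exists
\begin{enumerate}
\item[(i)] in the quadric $Q^v$ if and only if $v\ge2p+1$, or $v=2p$ and $p$ is odd;
\item[(ii)] in $Sp(r)/U(r)$ if and only if $c\ge r$;
\item[(iii)] in $SO(2r)/U(r)$ if and only if $c\ge r-1$.
\end{enumerate}
In ${\rm Gr}(k,n;\C)$, $2\le k\le n-2$, there is one if $c\ge n-1$ and there is none if $c\le n-3$.
\end{thm}

For comparison, the theorem of [N-W] excludes real analytic Levi flat submanifolds when $c<\ell/2$, where $\ell$ is the complex positivity of $V$ as defined there. One has $\ell=v$ for $\Pb^v$, $\ell=r$ for $Sp(r)/U(r)$ and $\ell=n-1$ for ${\rm Gr}(k,n;\C)$. In the last two families the true bound is therefore about twice as large.

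These results rest on an algebraicity theorem, which holds for all $p\ge1$ and in any codimension.

\begin{thm}\label{chow}
Let $M\subset\Pb^v$ be a compact smooth Levi flat submanifold of dimension $2p+1$ without transverse invariant measure. Then the Zariski closure $Z$ of $M$ is irreducible of dimension $p+1$. There are a projective resolution $f:X\to Z$ and a Levi flat hypersurface of $X$ such that $f$ embeds a neighborhood of the hypersurface in $\Pb^v$ and maps the hypersurface onto $M$.
\end{thm}

It also answers the question of Ni and Wolfson.

\begin{cor}\label{pione}
A compact smooth Levi flat submanifold of a projective manifold has infinite fundamental group. Hence an irreducible Hermitian symmetric space of compact type with complex positivity $\ell$ contains no compact smooth Levi flat submanifold of dimension $m\ge2(v+1)-\ell$.
\end{cor}

\section{\bf The Zariski closure of a Levi flat submanifold}

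Let $M\subset\Pb^v$ be as in Theorem \ref{chow}. A {\it box} consists of affine coordinates $(z,w,u)\in\C^p\times\C\times\C^{v-p-1}$ and a smooth parametrization
$$(z,t)\mapsto(z,W(z,t),U(z,t)),\qquad |z|<4,\quad -2<t<2,$$
of an open subset of $M$, holomorphic in $z$, with $W_t=\p W/\p t\ne0$. The plaques of $\F$ are the sets where $t$ is constant. Fix finitely many boxes such that the sets $\{|z|<1,|t|<1\}$ cover $M$, and let $K_i(a)$ be the subset $\{|z|\le a,|t|\le1\}$ of the $i$-th box.

Let $\Delta$ be the Laplacian of the induced K\"ahler metric on the leaves. A probability measure $\mu$ on $M$ is {\it harmonic} if $\int\Delta\phi\,d\mu=0$ for all smooth $\phi$. Equivalently, it is invariant under leafwise diffusion [G]. Given a metric on the real line bundle $N=TM/T\F$, let $\rho$ be the length of the class of $\p/\p t$. The function $\Delta\log\rho$ does not depend on the box.

\begin{lem}\label{metric}
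The metric on $N$ can be chosen so that $\Delta\log\rho<0$.
\end{lem}

\begin{proof}
We use Theorem 1.1 and Theorem B of [D-K]. A smooth codimension one foliation of a compact manifold without transverse invariant measure has finitely many minimal sets. Each carries a unique harmonic measure $\mu_j$, whose Lyapunov exponent is negative. The diffusions of any continuous $\phi$ converge uniformly to $\sum p_j\int\phi\,d\mu_j$, with continuous functions $p_j\ge0$ independent of $\phi$.

It follows that every harmonic measure $\mu$ is a convex combination of the $\mu_j$. The Lyapunov exponent of $\mu_j$ is $\int\Delta\log\rho\,d\mu_j$ (see [C]), so $\int\Delta\log\rho\,d\mu<0$. If the affine space $\Delta\log\rho+\Delta C^\infty(M)$ missed the open cone of negative functions, the Hahn--Banach theorem would give a harmonic measure violating this inequality. So $\Delta(\log\rho+\phi)<0$ for some $\phi$, and we replace $\rho$ by $e^\phi\rho$.
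\end{proof}

Fix such a metric. The complex Hessian of $\log\rho$ in $z$ has a negative eigenvalue, uniformly on each $K_i(3)$. By Taylor's formula there are $\kappa>0$ and $0<\delta<1$ with the following property. For each $(z_0,t)\in K_i(2)$ there are a unit vector $\xi\in\C^p$ and a quadratic polynomial $g$, with $g(0)=0$ and uniformly bounded coefficients, such that
\begin{equation}\label{disc}
\log\rho(z_0+s\xi,t)+{\rm Re}\,g(s)\le\log\rho(z_0,t)-\kappa\qquad(s\in\C,\ |s|=\delta).
\end{equation}

\begin{prop}\label{complexify}
$M$ is a real hypersurface in a locally closed complex submanifold $Y\subset\Pb^v$.
\end{prop}

\begin{proof}
In each box put
$$D=\frac1{W_t}\frac{\p}{\p t},\qquad b_j=\frac{D^jU}{j!},\qquad \lambda=\frac{\rho}{|W_t|}.$$
The $b_j$ are holomorphic in $z$. Suppressing $z$, we have Taylor's formula
\begin{equation}\label{taylor}
\begin{split}
U(t_1)={}&\sum_{j=0}^kb_j(t)\big(W(t_1)-W(t)\big)^j\\
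&+(k+1)\int_t^{t_1}b_{k+1}(s)\big(W(t_1)-W(s)\big)^kW_t(s)\,ds,
\end{split}
\end{equation}
since the right side has zero derivative in $t$. We will show that $|b_j|\le C^j$. For $k\ge3$ define, in each box,
$$\psi_k=\max_{3\le j\le k}\frac{\log^+|b_j|}{j-2}-\log\lambda .$$
Then $\psi_k+\log\rho$ is continuous and plurisubharmonic in $z$. Let $A_k$ be the largest of the maxima of $\psi_k$ on the sets $K_i(2)$.

\medskip
{\it Claim. For each $\epsilon>0$ there is $A$, independent of $k$, such that if $A_k\ge A$ then $\psi_k\le A_k+\epsilon$ on every $K_i(3)$.}
\medskip

Let $x\in K_i(3)$, and mark the objects of the $i$-th box with a prime. The point $x$ is also a point $(z_0,t)$ of some $K_l(1)$, whose objects we leave unmarked. Put $r=e^{-A_k}$ and fix $0<\eta<1/4$. In what follows $r$ is small in terms of $\eta$. Constants may depend on $\eta$, but not on $k$ or $x$.

Consider the complex submanifold $Y_k$ parametrized by
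$$\Psi(z,\zeta)=\Big(z,\ W(z,t)+\zeta,\ \sum_{j=0}^kb_j(z,t)\zeta^j\Big).$$
The image of $d\Psi$ at $(z_0,0)$ is $T_xM+JT_xM$. Therefore the differential $B$ of $(z',w')\circ\Psi$ at this point is invertible, and by compactness $B^{-1}$ is bounded. The class of $d\Psi(z_1,\zeta_1)$ in
$$(T_xM+JT_xM)/T_x\F=N_x\otimes\C$$
is that of $(\zeta_1/W_t)\,\p/\p t$, so it has length $\lambda(x)|\zeta_1|$. Computing this length in the other box we find that
\begin{equation}\label{linear}
B(z_1,\zeta_1)=(0,\zeta')\quad\Longrightarrow\quad
\lambda(x)|\zeta_1|=\lambda'(x)|\zeta'|,\quad |z_1|\le L\lambda'(x)|\zeta'|,
\end{equation}
for a constant $L$. Let
$$\Omega=\{|z-z_0|\le(L+1)r,\ \ \lambda(x)|\zeta|\le(1-\eta)r\}.$$
By the definition of $r$ we have $|b_j|\le(\lambda/r)^{j-2}$ on $K_l(2)$ for $3\le j\le k$. On $\Omega$ we have $\lambda(z,t)|\zeta|\le(1-\eta/2)r$, and so
$$\sum_{j=3}^k|b_j||\zeta|^j\le 2|\zeta|^2/\eta.$$
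Thus on $\Omega$ the map $\Psi$ differs from its first order Taylor polynomial by $O(r^2)$. The same holds after the projective change to the primed coordinates.

By \eqref{linear}, $(z_0,0)+B^{-1}$ maps the disc $\{0\}\times\{\lambda'(x)|\zeta'|\le(1-2\eta)r\}$ into $\Omega$, at distance at least $C^{-1}r$ from $\p\Omega$. At half that distance from $\p\Omega$, the derivative of the $O(r^2)$ error is $O(r)$ by Cauchy's estimate. The contraction principle now inverts $(z',w')\circ\Psi$ holomorphically over this disc, with an inverse that is affine up to $O(r^2)$. So $Y_k$ contains a holomorphic curve through $x$ given in primed coordinates by
$$\zeta'\mapsto\big(z'(x),\ w'(x)+\zeta',\ q(\zeta')\big),\qquad\lambda'(x)|\zeta'|\le(1-2\eta)r,$$
where $q$ is affine up to $O(r^2)$.

By \eqref{taylor}, the distance to $Y_k$ vanishes on $M$ to order $k+1$ at $x$. Near $x$, $Y_k$ is a graph over $(z',w')$. Hence $U'-q(W'-w'(x))$ vanishes to order $k+1$ at $x$ along the curve $z'=z'(x)$ in $M$. Applying powers of $D'$ we see that $b_j'(x)$ is the $j$-th Taylor coefficient of $q$, for $j\le k$. Cauchy's estimate gives
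$$|b_j'(x)|\le Cr^2\Big(\frac{\lambda'(x)}{(1-2\eta)r}\Big)^j,\qquad 3\le j\le k,$$
and therefore
$$\frac{\log|b'_j(x)|}{j-2}-\log\lambda'(x)\le A_k+\frac{C}{j-2}-3\log(1-2\eta).$$
Choose $\eta$, and then $j_0$, so that the right side is at most $A_k+\epsilon$ for $j\ge j_0$. The terms of $\psi_k'(x)$ with $j<j_0$ or with $|b_j'(x)|\le1$ are bounded above by a constant, so they are at most $A_k$ when $A_k$ is large. This proves the claim.

\medskip
Take $\epsilon=\kappa/2$ and suppose that $A_k\ge A$. Let $(z_0,t)\in K_i(2)$ be a point where $A_k$ is attained. The function $(\psi_k+\log\rho)(z_0+s\xi,t)+{\rm Re}\,g(s)$ is subharmonic on $|s|\le\delta$. The maximum principle, the claim and \eqref{disc} give $A_k\le A_k+\epsilon-\kappa$, which is false. So $A_k<A$ for all $k$, and $|b_j|\le C^j$ on each $K_i(2)$ for $j\ge1$.

The remainder in \eqref{taylor} now tends to zero for $t_1$ near $t$. Thus $M$ lies locally in the complex submanifold
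$$u=\sum_{j\ge0} b_j(z,t)\big(w-W(z,t)\big)^j$$
of dimension $p+1$. A holomorphic function that vanishes on a real hypersurface vanishes identically. So the germ of this submanifold at each point of $M$ is unique, and the germs glue along $M$ to give $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chow}]
Give $Y$ a Hermitian metric that induces the chosen metric on $TY/T\F=N\otimes\C$ along $M$. Let $Y(r)$ be the set of points of $Y$ at distance at most $r$ from $M$. It is compact for small $r$. For $(z,t)\in K_i(3)$ and small $a\in\C$, let $\Theta(z,t,a)$ be the nearby point of $Y$ with coordinates $z$ and $w=W+aW_t$. It is holomorphic in $(z,a)$, and
$$\dist(\Theta(z,t,a),M)=\rho(z,t)\,|{\rm Im}\,a|+O(|a|^2).$$
Every point near $M$ is of the form $\Theta(z_0,t,a)$, with $(z_0,t)$ in some $K_i(2)$ and $a$ purely imaginary. It is the center of the holomorphic disc
$$s\mapsto\Theta(z_0+s\xi,\,t,\,ae^{g(s)}),\qquad |s|\le\delta.$$
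Fix a small $r$ and put $r'=e^{-\kappa/2}r$. By \eqref{disc}, if the center lies in $Y(r)$ then the boundary lies in $Y(r')$. So for a homogeneous polynomial $F$ of degree $m$, measured in the Fubini--Study norm,
$$\max_{Y(r)}|F|\le C^m\max_{Y(r')}|F|.$$
Cover $Y(r')$ by finitely many coordinate balls of $Y$ whose doubles lie in $Y(r)$. If $F|_Y$ vanishes to order $k$ at their centers, the Schwarz lemma gives
$$\max_{Y(r')}|F|\le2^{-k}C^m\max_{Y(r)}|F|.$$
For $k>2m\log_2C$ this forces $F|_Y=0$. The restrictions to $Y$ of the polynomials of degree $m$ therefore form a space of dimension $O(m^{p+1})$. Hence the Zariski closure of $Y$, which is also that of $M$, has dimension $p+1$. It is irreducible because $Y$ is a connected manifold.

At each of its points $Y$ is a smooth local branch of $Z$. So $Y$ lifts to an open subset of the smooth locus of the normalization of $Z$. Let $X$ be a projective resolution of the normalization that is an isomorphism over the smooth locus.
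\end{proof}

\begin{proof}[Proof of Corollary \ref{pione}]
Let $M\subset\Pb^v$ be compact and Levi flat, and suppose that its universal cover $\tilde M$ is compact. A transverse invariant measure would give a closed current of dimension $2p$ on $\tilde M$, positive on the $p$-th power of the K\"ahler form. This is impossible, since $H_{2p}(\tilde M;\R)=H^1(\tilde M;\R)=0$. So Proposition \ref{complexify} applies to $M$.

It also applies to the image of $M$ under $x\mapsto T_x\F$, which is a Levi flat submanifold of the Grassmann bundle of $p$-planes in $T\Pb^v$, a projective manifold. The resulting complex manifold projects biholomorphically onto $Y$ near $M$. Thus $T\F$ extends to a holomorphic field of $p$-planes along $Y$. This field is tangent to $Y$ and integrable at the points of $M$, and hence everywhere. So the holonomy of a loop in a leaf is the restriction of a holomorphic germ to an arc. If it is trivial on one side, it is trivial.

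But Haefliger [H] showed that a smooth codimension one foliation of a compact simply connected manifold has a loop whose holonomy is trivial on exactly one side. This contradiction proves the first assertion. The second follows because a smooth Levi flat submanifold in the stated range is simply connected [N-W].
\end{proof}

\section{\bf The harmonic current of a Levi flat hypersurface}

Let $M$ be a compact Levi flat submanifold of a K\"ahler manifold. Boxes are defined as before, using local holomorphic coordinates. By [G] there is a harmonic measure $\mu$, and in a box $\mu=h_t\,d{\rm vol}\,d\nu(t)$. Here $\nu$ is a measure and $h_t$ is a positive harmonic function on the plaque $P_t$. Normalize $h_t(0)=1$. By Harnack's inequality and elliptic estimates, $h_t$, $1/h_t$ and the derivatives of $h_t$ along the plaques are locally bounded in $(z,t)$. On an overlap $h_t$ changes by a factor constant on plaques, and $\nu$ changes by the inverse factor. Hence
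$$T=\int h_t\,[P_t]\,d\nu(t),\qquad
\Phi=\int\frac{i\,\p h_t\wedge\db h_t}{h_t}\wedge[P_t]\,d\nu(t)$$
are globally defined positive currents, of bidimensions $(p,p)$ and $(p-1,p-1)$. Transverse invariant measures correspond to the case $h_t\equiv1$, that is, $\Phi=0$.

If there is no compact leaf then $\nu$ has no atoms. Indeed, an atom gives a leaf on which $\mu$ has a positive, harmonic, integrable density. By Harnack's inequality the density at a point is at most a constant times the mass of the unit ball about that point in the leaf. On a noncompact leaf it would tend to zero at infinity, against the maximum principle.

Call a current {\it subordinate to $\mu$} if it is supported on $M$ and in each box it equals $\int\eta_t\wedge[P_t]\,d\nu(t)$, where the forms $\eta_t$ on $P_t$ are measurable and locally bounded in $(z,t)$. The currents $T$, $\Phi$ and $i\p\db T$ are subordinate to $\mu$.

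For the rest of this section $M$ is a hypersurface, without transverse invariant measure, in a compact K\"ahler manifold $(X,\omega)$ of dimension $n=p+1\ge3$. For a current $S$ we write $S_s=e^{-s\square}S$, where $\square$ is the Hodge Laplacian of $X$.

\begin{lem}\label{heat}
If $S$ and $S'$ are subordinate to $\mu$ and $\gamma$ is a smooth form, then $\int_XS_s\wedge S'\wedge\gamma\to0$ as $s\to0$.
\end{lem}

\begin{proof}
Let $\vartheta$ be a local unit $(1,0)$-form along $M$ that annihilates $T\F$. As a form with measure coefficients, $S=(i\vartheta\wedge\bar\vartheta\wedge\eta)\,\mu$ with $\eta$ bounded, and likewise for $S'$. Let $d=\dist(x,y)$, and let $\Pi$ be parallel translation from $y$ to $x$. Near the diagonal the heat kernel is
$$(4\pi s)^{-n}e^{-d^2/4s}\big(a(x,y)\,\Pi+O(s)\big)+O(s),$$
with $a$ a smooth function, and away from the diagonal it is $O(s)$ ([B-G-V], Theorems 2.26 and 2.30). The map $\Pi$ preserves exterior products and conjugation. For $x,y\in M$ we have $\Pi\vartheta(y)\wedge\vartheta(x)=O(d)$, and so
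$$\Pi(\vartheta\wedge\bar\vartheta)(y)\wedge(\vartheta\wedge\bar\vartheta)(x)=O(d^2).$$
The integral is therefore bounded by a constant times
$$s+\iint s^{-n}(d^2+s)e^{-d^2/4s}\,d\mu\,d\mu\ \le\ s+C\iint s^{-p}e^{-d^2/8s}\,d\mu\,d\mu .$$
In a box $d^2$ is comparable to $|z-z'|^2+|t-t'|^2$. Integrating in $z$ and $z'$ leaves finitely many integrals $\iint e^{-|t-t'|^2/Cs}\,d\nu\,d\nu$ over compact squares. These tend to zero because $\nu$ has no atoms.
\end{proof}

\begin{prop}\label{class}
There is a $(2,0)$-form $\sigma$ with $L^2$ coefficients such that $\hat T=T+\sigma+\bar\sigma$ is closed. Its class $\tau$ is of type $(1,1)$, and:
\begin{enumerate}
\item[(i)] For every closed smooth $(n-2,n-2)$-form $\gamma$,
$$\int_X\tau^2\,[\gamma]=2\int_X\sigma\wedge\bar\sigma\wedge\gamma.$$
\item[(ii)] $\Phi$ is closed and nonzero, and $\int_X\tau\,[\Phi]\,[\gamma]=0$ for every closed smooth $(n-3,n-3)$-form $\gamma$.
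\end{enumerate}
\end{prop}

\begin{proof}
Since the $h_t$ are harmonic, $\p\db T\wedge\omega^{n-2}=0$. We first show that $\p\db T=0$.

Let $E$ be an eigenspace of $\square$ on forms of all degrees. It is preserved by $\p$, $\db$, their adjoints, $*$ and multiplication by $\omega$. The component $\theta$ of $T$ in $E$ is a real $(1,1)$-form with $\p\db\theta\wedge\omega^{n-2}=0$. Put
$$Q(\theta)=\int_X\theta\wedge i\p\db\theta\wedge\omega^{n-3}.$$
Let $\theta'$ be the part of $\theta$ orthogonal to $\p E^{0,1}+\db E^{1,0}$. Then $\theta'$ is real and coclosed, $\p\db\theta'=\p\db\theta$, and $Q(\theta')=Q(\theta)$ by Stokes' theorem. Write $\theta'=\theta_0+\phi\,\omega$ with $\theta_0$ primitive. The form
$$*\theta'=-\frac{\theta_0\wedge\omega^{n-2}}{(n-2)!}+\frac{\phi\,\omega^{n-1}}{(n-1)!}$$
is closed, so
$$d\theta'\wedge\omega^{n-2}=\frac n{n-1}\,d\phi\wedge\omega^{n-1}.$$
It follows that $\p\db\phi\wedge\omega^{n-1}=0$, so $\phi$ is constant. The same identity then shows that $\p\theta'$ is primitive. By the pointwise Hodge--Riemann relations,
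$$Q(\theta)=-\int_Xi\,\p\theta'\wedge\db\theta'\wedge\omega^{n-3}=c_n\|\p\theta'\|^2,$$
where $c_n\ne0$ depends only on $n$.

Now let $\theta_j$, $j\ge1$, be the components of $T$ in the different eigenspaces, with eigenvalues $e_j$. Then
$$\int_XT_s\wedge i\p\db T\wedge\omega^{n-3}=\sum_je^{-se_j}Q(\theta_j)=c_n\sum_je^{-se_j}\|\p\theta_j'\|^2.$$
By Lemma \ref{heat} this tends to zero with $s$. So every $\p\theta_j'$ vanishes, and $\p\db T=0$.

The current $\p T$ is thus $d$-closed and $\p$-exact. The $\p\db$-lemma gives a $\p$-exact $(2,0)$-current $\sigma$ with $\db\sigma=-\p T$. Then $\hat T$ is closed. It has the same harmonic part as $T$, so $\tau$ is of type $(1,1)$. For $\gamma$ as in (i), comparison of bidegrees gives
$$\int_X\tau^2[\gamma]=\int_X\hat T_s\wedge\hat T\wedge\gamma
=\int_XT_s\wedge T\wedge\gamma+\int_X(\sigma_s\wedge\bar\sigma+\bar\sigma_s\wedge\sigma)\wedge\gamma .$$
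The first term on the right tends to zero by Lemma \ref{heat}. For $\gamma=\omega^{n-2}$ the second is a fixed positive multiple of $\|\sigma_{s/2}\|^2$. Hence $\sigma\in L^2$, and (i) follows by letting $s\to0$.

Since $\int\p\db h_t\wedge[P_t]\,d\nu=0$, the function $h_t$ is pluriharmonic for almost every $t$. So $\p h_t\wedge\db h_t/h_t=\p\db(h_t\log h_t)$, and $\Phi$ is closed. It is nonzero because there is no transverse invariant measure. Finally $\int\tau[\Phi][\gamma]=\int T_s\wedge\Phi\wedge\gamma$ by bidegrees, and this tends to zero by Lemma \ref{heat}.
\end{proof}

\section{\bf The relative geometry of a Levi flat submanifold and its translates}

Let $V=G/P$ be a rational homogeneous manifold, with $G$ complex and connected. Fix a projective embedding of $V$, and let $H$ denote both the Fubini--Study form and the hyperplane class. Let $M\subset V$ be a compact Levi flat submanifold with $p\ge2$.

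Fix a smooth compactly supported probability density $\chi$ on the Lie algebra $\mathfrak g$. For $g\in G$ let $\Gamma_g=\{(gy,y)\}\subset V\times V$, and put
$$\Xi_\epsilon=\int_{\mathfrak g}[\Gamma_{\exp(\epsilon a)}]\,\chi(a).$$
This is a closed, strongly positive $(v,v)$-current in the class of the diagonal. For small $\epsilon>0$ it is a smooth form. Indeed, it is the push-forward of the form $\chi$ from $\mathfrak g\times V$ by $(a,y)\mapsto(\exp(\epsilon a)y,y)$, and this map is a submersion on the support of $\chi$.

\begin{lem}\label{translate}
Let $\mu$ be a harmonic measure on $M$ for which $\nu$ has no atoms. If $S$ and $S'$ are subordinate to $\mu$ and $\gamma$ is a smooth form on $V\times V$, then
$$\int_{V\times V}(S\otimes S')\wedge\Xi_\epsilon\wedge\gamma\to0\qquad\text{as }\epsilon\to0.$$
\end{lem}

\begin{proof}
The support of $\Xi_\epsilon$ is within $O(\epsilon)$ of the diagonal, so by a partition of unity we may work in one box. In local coordinates write the points of $V\times V$ as $(y+\epsilon\xi,y)$. The map above becomes
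$$(a,y)\mapsto(\xi,y)=\big(\epsilon^{-1}(\exp(\epsilon a)y-y),\ y\big).$$
It is smooth in $\epsilon$ up to $\epsilon=0$, where it is still a submersion because $\mathfrak g$ spans $TV$. So in the coordinates $(\xi,y)$ the form $\Xi_\epsilon$ has uniformly bounded coefficients and is supported in $|\xi|\le C$.

Write the plaques as graphs $z\mapsto(z,F(z,t))$. Parametrize $P_{t'}\times P_t$ by $(\zeta,z)$, where
$$y=(z,F(z,t)),\qquad\xi=\Big(\zeta,\ \frac{F(z+\epsilon\zeta,t')-F(z,t)}\epsilon\Big).$$
On the support of $\Xi_\epsilon$ we have $|\zeta|\le C$ and $|t-t'|\le C\epsilon$. There the first derivatives of $(\xi,y)$ in $(\zeta,z)$ are uniformly bounded. Each pair of plaques therefore contributes a bounded amount. The total is at most $C(\nu\otimes\nu)\{|t-t'|\le C\epsilon\}$, which tends to zero.
\end{proof}

We use some standard facts (see [Bri]). The Schubert classes form a basis of $H^*(V;\R)$ that is its own dual basis up to order. A product of two of them is a nonnegative combination of Schubert classes. By averaging over $G$, each is represented by a smooth, closed, strongly positive form. So a real class that pairs nonnegatively with all such forms is a nonnegative combination of Schubert classes. We call such a class {\it effective}.

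\begin{prop}\label{measure}
If $M$ has a transverse invariant measure, then there is a nonzero effective class $\alpha\in H^{2c}(V;\R)$ with $\alpha^2=0$.
\end{prop}

\begin{proof}
If there is a compact leaf, let $\alpha$ be its class. Its normal bundle in $V$ contains the real line bundle $N$, so the real Euler class vanishes and $\alpha^2=0$. Otherwise let $\alpha$ be the class of the closed current $T$ defined by the invariant measure. For a closed form $\gamma$ on $V$,
$$\int_V\alpha^2[\gamma]=\int_{V\times V}(T\otimes T)\wedge\Xi_\epsilon\wedge{\rm pr}_2^*\gamma,$$
and this tends to zero by Lemma \ref{translate}.
\end{proof}

When $M$ has no transverse invariant measure, Theorem \ref{chow} gives $f:X\to V$. We regard $M$ as lying in both $X$ and $V$, and write $H$ also for $f^*H$. Choose a K\"ahler form $\omega$ on $X$, and let $T$, $\Phi$, $\sigma$, $\tau$ be as in Proposition \ref{class}. Put
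$$\alpha=f_*\tau\in H^{2c}(V;\R),\qquad\beta=f_*[\Phi]\in H^{2c+2}(V;\R).$$
The class $\alpha$ pairs with a closed $(p,p)$-form as $T$ does. So $\alpha$ and $\beta$ are effective and nonzero.

\begin{proof}[Proof of Theorem \ref{schubert}]
Suppose that there is no transverse invariant measure. Let $\gamma$ be a closed form on $V$ of type $(k,k)$; such forms represent all of $H^*(V)$. By bidegrees,
$$\int_V\alpha\beta[\gamma]=\int(f_*\hat T\otimes\Phi)\wedge\Xi_\epsilon\wedge{\rm pr}_2^*\gamma
=\int(T\otimes\Phi)\wedge\Xi_\epsilon\wedge{\rm pr}_2^*\gamma.$$
Lemma \ref{translate} gives $\alpha\beta=0$, and in the same way $\beta^2=0$. If there is a transverse invariant measure, these two equations hold with $\alpha$ from Proposition \ref{measure} and $\beta=\alpha H$. In both cases take for $s$ and $s'$ any Schubert classes that occur in $\alpha$ and $\beta$.
\end{proof}

Theorem \ref{schubert} gives no information when $v=2p$. In that case we use the following pair of inequalities. Put
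$$d_j=\int_X\tau^jH^{p+1-j},\qquad j=0,1,2.$$
Since $H$ is semipositive on $X$ and positive near $M$, both $d_0$ and $d_1$ are positive.

\begin{thm}\label{index}
Suppose that $M$ has no transverse invariant measure. Then:
\begin{enumerate}
\item[(i)] $d_0d_2<d_1^2$.
\item[(ii)] If $v=2p$, then $\int_V\alpha^2\le\int_Vf_*(\tau^2)\cdot f_*1$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) For $\delta>0$ the form $\omega_\delta=H+\delta\omega$ is K\"ahler. Choose $a_\delta\in\R$ so that the class $\tau-a_\delta[\omega_\delta]$ is primitive for $\omega_\delta$. Then $a_\delta\to d_1/d_0$ as $\delta\to0$. The $\omega_\delta$-harmonic representative $\theta_\delta$ of this class is a primitive real $(1,1)$-form, so
$$(p-1)!\,\|\theta_\delta\|^2_{L^2(\omega_\delta)}=-\int_X\theta_\delta^2\wedge\omega_\delta^{p-1}\ \longrightarrow\ \frac{d_1^2}{d_0}-d_2 .$$
Suppose that $d_0d_2\ge d_1^2$. Then these norms tend to zero. On a neighborhood of $M$ the metrics $\omega_\delta$ converge smoothly to the nondegenerate metric $H$. Interior elliptic estimates show that $\theta_\delta\to0$ uniformly on $M$, which contains the support of $\Phi$. By Proposition \ref{class}(ii),
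$$0=\int_X(\theta_\delta+a_\delta\omega_\delta)\wedge\Phi\wedge H^{p-2}\ \longrightarrow\ \frac{d_1}{d_0}\int_X\Phi\wedge H^{p-1}>0,$$
a contradiction.

(ii) The form $\Xi=(f\times f)^*\Xi_\epsilon$ is smooth, closed and strongly positive. It has bidegree $(2p,2p)$ on the $(2p+2)$-dimensional manifold $X\times X$. Therefore
$$\langle a,b\rangle=\int_{X\times X}a\wedge\bar b\wedge\Xi$$
is a positive semidefinite Hermitian form on the $L^2$ forms of type $(2,0)$. Let $\sigma_1$ and $\sigma_2$ be the pull-backs of $\sigma$ by the two projections. The $(2,2)$-part of $\hat T\otimes\hat T$ is $T\otimes T+\sigma_1\wedge\bar\sigma_2+\bar\sigma_1\wedge\sigma_2$. Hence
\begin{equation}\label{cs}
\begin{split}
\int_V\alpha^2&=\int(T\otimes T)\wedge\Xi+2\,{\rm Re}\langle\sigma_1,\sigma_2\rangle\\
&\le\int(T\otimes T)\wedge\Xi+\langle\sigma_1,\sigma_1\rangle+\langle\sigma_2,\sigma_2\rangle .
\end{split}
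\end{equation}
For $j=1,2$, the fiber integral $({\rm pr}_j)_*\Xi$ is a smooth closed $(p-1,p-1)$-form on $X$ in the class $f^*f_*1$. So Proposition \ref{class}(i) gives, for every small $\epsilon$,
$$\langle\sigma_j,\sigma_j\rangle=\int_X\sigma\wedge\bar\sigma\wedge({\rm pr}_j)_*\Xi=\frac12\int_Vf_*(\tau^2)\cdot f_*1.$$
The remaining term of \eqref{cs} equals $\int_{V\times V}(T\otimes T)\wedge\Xi_\epsilon$. It tends to zero with $\epsilon$ by Lemma \ref{translate}.
\end{proof}

Examples come from translating a complex submanifold.

\begin{prop}\label{examples}
Let $L\subset V$ be a compact complex submanifold with $[L]^2=0$. Then for $1\le q\le\dim L$ there is a compact real analytic Levi flat submanifold of dimension $2q+1$ in $V$.
\end{prop}

\begin{proof}
The normal bundle of $L$ is generated by $\mathfrak g$. For generic $a\in\mathfrak g$ the corresponding section is transverse to the zero section. Its zero set is analytic and has class $[L]^2=0$ in $V$, so it is empty. Thus the vector field $a$ is nowhere tangent to $L$. This remains true for a generic linear section of $L$, so we may assume that $\dim L=q$. The map $(\zeta,y)\mapsto\exp(\zeta a)y$ then embeds the product of a small disc and $L$. Take the image of the product of a circle and $L$.
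\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $v\ge2p+1$, apply Proposition \ref{examples} to a linear $\Pb^p$. If $v\le2p$, then $\Pb^v\subset\Pb^{2p}$, so it suffices to exclude $M\subset\Pb^{2p}$. No nonzero class in $H^{2p}(\Pb^{2p})$ has square zero. By Proposition \ref{measure} there is no transverse invariant measure. We have
$$f_*1=d_0H^{p-1},\qquad\alpha=d_1H^p,\qquad f_*(\tau^2)=d_2H^{p+1}.$$
Theorem \ref{index} now reads $d_0d_2<d_1^2\le d_0d_2$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classical}]
We begin with existence. In $Q^v$ take for $L$ a linear $\Pb^p$. Its class has square zero if $v>2p$, or if $v=2p$ and $p$ is odd. In $Sp(r)/U(r)$ and $SO(2r)/U(r)$ take the maximal isotropic subspaces that contain a given isotropic line. In ${\rm Gr}(k,n;\C)$ take the subspaces that contain a given line and lie in a given hyperplane through that line. These three submanifolds have codimensions $r$, $r-1$ and $n-1$, and each is disjoint from its generic translate. Proposition \ref{examples} applies in all cases.

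Conversely, suppose that $M$ exists, and let $s,s'$ be given by Theorem \ref{schubert}.

{\it Quadrics.} If $v<2p$ then $2c+1\le v$ and $s=H^c$, so $s\cdot s'\ne0$, a contradiction. Let $v=2p$ with $p$ even. The classes $A,B$ of the two families of linear $\Pb^p$ are an orthonormal basis of the middle cohomology, and $H^p=A+B$. So there is no transverse invariant measure, by Proposition \ref{measure}. Write $\alpha=xA+yB$. Then $x+y=d_1$, and $f_*1=\frac12d_0H^{p-1}$. Theorem \ref{index} gives the contradiction
$$\tfrac12d_1^2\le x^2+y^2\le\tfrac12d_0d_2<\tfrac12d_1^2.$$

In the remaining cases we use that the product of two Schubert classes is nonzero if and only if the diagram of one is contained in the dual diagram of the other.

{\it Lagrangian Grassmannians and spinor varieties.} Put $R=r$ and $R=r-1$, respectively. The Schubert classes are indexed by the subsets $I$ of $\{1,\dots,R\}$, viewed as strict partitions. The codimension $|I|$ is the sum of the elements, and the dual class corresponds to the complement. Let $s,s'$ correspond to $I,I'$. Since $s\cdot s'=0$, there is $j$ such that $I$ has more elements $\ge j$ than the complement of $I'$ has. So the numbers $a,b$ of elements $\ge j$ in $I,I'$ satisfy $a+b\ge R-j+2$. In particular $a,b\ge1$, and
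$$2c+1=|I|+|I'|\ge\big(j+2(a-1)\big)+\big(j+2(b-1)\big)\ge2R.$$
Hence $c\ge R$.

{\it Grassmannians.} Let $s,s'$ correspond to Young diagrams $I,I'$ in the $k\times(n-k)$ rectangle. Call two cells opposite if the half turn of the rectangle exchanges them. A product of two Schubert classes vanishes exactly when a cell of one diagram is opposite to a cell of the other. So $I'$ contains opposite cells $(i,a)$ and $(j,b)$, where $i+j=k+1$ and $a+b=n-k+1$. Since $I'$ is a Young diagram we may assume $i\le j$ and $a\ge b$. Then $a\ge2$, and
$$c+1=|I'|\ge ia+(j-i)b=n-1+(i-1)(a-2)+(j-i-1)(b-1).$$
If $j>i$ this is at least $n-1$. If $j=i$, then $i\ge2$ and it is at least $n-2+a-b$. Thus $c\le n-3$ forces $i=j$ and $a=b$, with $I'$ equal to the $i\times a$ rectangle. But $I$ contains a cell opposite to a cell of $I'$, so it contains $(i,a)$ and with it all of $I'$. This is impossible, as $|I|<|I'|$. Hence $c\ge n-2$.
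\end{proof}

We have not decided the case $c=n-2$ in the Grassmannians other than ${\rm Gr}(2,4;\C)=Q^4$, nor the exact range in the two exceptional spaces.

\end{document}
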